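\documentclass[a4paper]{amsart}
\usepackage{amsmath,amssymb,mathrsfs}
\newcommand{\RR}{\mathbb{R}}\newcommand{\CC}{\mathbb{C}}\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\TT}{\mathbb{T}}\newcommand{\EE}{\mathbb{E}}
\newcommand{\ii}{\mathrm{i}}\newcommand{\eul}{\mathrm{e}}\newcommand{\Id}{\,\mathrm{d}}
\newcommand{\ve}{\varepsilon}\newcommand{\vp}{\varphi}\newcommand{\ren}{\mathrm{ren}}
\newcommand{\mc}{\mathcal}\newcommand{\ms}{\mathsf}
\newcommand{\tn}[1]{|\!|\!|#1|\!|\!|}
\DeclareMathOperator{\tr}{tr}\DeclareMathOperator{\Tr}{Tr}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\numberwithin{equation}{section}

\title[The Yukawa model in $2+1$ dimensions]{Feynman--Kac formula and Wightman fields for the Yukawa model in $2+1$ dimensions at arbitrary coupling}
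\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We construct the Yukawa model in three space-time dimensions, the Lorentz invariant theory with pair creation behind the two-dimensional relativistic Nelson model. For all values of the coupling constant and the masses, and for scalar as well as pseudoscalar coupling, the ultraviolet and volume cutoffs are removed along suitable sequences. The limiting Schwinger functions satisfy the Osterwalder--Schrader axioms other than clustering, rotation invariance included. They therefore define a Wightman theory, whose vacuum may be degenerate. The fields have canonical short distance singularities and a non-zero truncated three-point function. The discrete chiral symmetry is spontaneously broken when the squared boson mass parameter is sufficiently negative.
\end{abstract}

\maketitle

\section{Introduction}

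\subsection{General introduction}

Nelson's model arises from Yukawa's theory of nucleons and mesons when spin and pair creation are suppressed. With a relativistic kinetic energy it can be renormalized in two spatial dimensions \cite{Sl}. Hinrichs and Matte \cite{HM} found a Feynman--Kac formula for the resulting Hamiltonian, and energy bounds that hold at every coupling. Without pair creation, however, the model is not Lorentz invariant. The theory it stands in for is the Yukawa model in three space-time dimensions, $Y_3$. This article constructs $Y_3$, again at every coupling.

In two space-time dimensions the Yukawa model is classical: see \cite{Se,SS} for stability and \cite{MS76,CR} for the Wightman axioms at weak coupling. For $Y_3$ the closest earlier work is the treatment of ultraviolet stability by Magnen and S\'en\'eor \cite{MS80}; see \cite{Su} for a survey. More recent work concerns Hamiltonian toy models \cite{AM} and the stochastic quantization of regularized two-dimensional models \cite{CHP}. We know of no infinite volume construction of $Y_3$ that reaches arbitrary coupling. Expansions around the free theory are not available there, and neither are the correlation inequalities known for $\phi^4_3$. Rotation invariance is a separate difficulty. It is left open, for example, by the construction of $\phi^4_3$ at all couplings in \cite{GH}.

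Our proof has four parts.

First, we put only the boson on a lattice and keep the fermions in the continuum, in the spirit of \cite{tH}. The Gaussian domination argument of Fr\"ohlich, Simon and Spencer \cite{FSS} then bounds all correlation functions, apart from the mean of the boson field.

Second, we decompose the fermion current into scales by finite propagation speed, as is done for covariances in \cite{Ba}. Each scale is a smooth local function of the rough boson field, by a paracontrolled ansatz \cite{GIP} in which the singular product cancels. The scales are summed with the help of the Da Prato--Debussche splitting \cite{DPD}. This bounds the mean and shows that the interaction survives. Closing estimates through the field equation is an idea from \cite{BFS}.

Third, we deduce rotation invariance from reflection positivity in coordinate and diagonal planes, by continuation in the rotation angle. This is related to the finite covariance theorem of \cite{BEG}, and Qiu \cite{Q} recently used such an argument for two-point functions of spin models. We need all correlation functions. Moreover, no torus is reflection positive in both kinds of planes. We compare two tori by means of generic infinitesimal perturbations, a device from the convexity theory of lattice gases \cite{Is}.

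Fourth, the Pauli principle and a Kramers degeneracy yield an $L^4$-bound on the fermion propagator that is uniform in the fermion mass. This gives access to the scalar model, where the Dirac operator can have zero modes.

We do not prove uniqueness of the limit, uniqueness of the vacuum, or a mass gap.

\subsection*{Structure and notation}

The model is defined below and the results are stated in Section~\ref{sec:main}. Section~\ref{sec:proof} derives them from five propositions. These are proved in Sections~\ref{sec:dirac} (rough Dirac operators), \ref{sec:cutoff} (the cutoff model), \ref{sec:current} (the current), \ref{sec:diag} (diagonal reflections) and \ref{sec:rot} (rotations).
\begin{itemize}
\item $B_r\subset\RR^3$ is the ball of radius $r$ about $0$, and $b_*=1+|b|$ for $b\in\RR$.
\item $\|\cdot\|_q$ is the norm in $L^q(\mathrm{d}x)$, and $\|\cdot\|_{(q)}$ is the $L^q$-norm of a random variable.
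\item For a distribution $\eta$ we write $\eta(f)=\int\eta f$ and $\eta_{x,r}=r\eta(x+r\,\cdot\,)$.
\item $C^s=B^s_{\infty,\infty}$. Basic facts on Besov spaces are taken from \cite{BCD}.
\item $\tr$ is the trace over spinor indices.
\item Unless stated otherwise, constants $C,c>0$ depend only on their subscripts, on the coupling constant $g$, and on an upper bound $M_0$ for the mass $M$.
\end{itemize}

\subsection{The Yukawa model in $2+1$ dimensions}

With the Pauli matrices $\sigma_1,\sigma_2,\sigma_3$ we form the anticommuting Hermitian $4\times4$ matrices
\[
\gamma_j=\begin{pmatrix}0&\sigma_j\\ \sigma_j&0\end{pmatrix},\quad j=1,2,3,\qquad
\gamma_4=\begin{pmatrix}1&0\\0&-1\end{pmatrix},\qquad
\gamma_5=\begin{pmatrix}0&-\ii\\ \ii&0\end{pmatrix}.
\]
The parameters are $g\in\RR\setminus\{0\}$, $M\ge0$, and two arbitrary real numbers $m^2$ and $h$. Up to a boson mass counterterm, the formal Euclidean action is
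\[
\int_{\RR^3}\Big(\tfrac12|\nabla\phi|^2+\tfrac12m^2\phi^2-h\phi+\bar\psi(\gamma\cdot\nabla+M+\ii g\gamma_5\phi)\psi\Big)\Id x .
\]
For $M>0$ and $h=0$ this is the pseudoscalar model. For $M=0$, replacing $\bar\psi$ by $-\ii\bar\psi\gamma_5$ turns the last term into $\bar\psi(\gamma'\cdot\nabla+g\phi)\psi$ with the Dirac matrices $\gamma_j'=-\ii\gamma_5\gamma_j$. This is the scalar model. A fermion mass in it is absorbed by a shift of $\phi$, which changes only the linear term. For $h=0$ the action has the symmetry
\begin{equation}\label{chiral}
\phi\mapsto-\phi,\qquad\psi\mapsto\gamma_4\gamma_5\psi,\qquad\bar\psi\mapsto\bar\psi\gamma_5\gamma_4,
\end{equation}
which for $M=0$ is the discrete chiral symmetry of the Gross--Neveu--Yukawa model.

The case $M=0$ will be reached as a limit, so let $M>0$. For bounded real $\eta$ put
\[
D_\eta=-\ii\gamma\cdot\nabla+g\gamma_5\eta,\qquad G_\eta=(\ii D_\eta+M)^{-1}.
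\]
Then $D_\eta$ is selfadjoint, $\|G_\eta\|\le1/M$, and
\begin{equation}\label{sym}
\gamma_4D_\eta\gamma_4=-D_\eta,\qquad\gamma_4\gamma_5D_\eta\gamma_5\gamma_4=D_{-\eta}.
\end{equation}

Let $a>0$ be small, $L\in2a\mathbb N$ and $L\ge\max\{10,1/M\}$. We use the two rectangular tori
\[
\TT_L=\RR^3/L\ZZ^3,\qquad\TT_L'=\RR^3/L\big(\ZZ(e_1+e_2)+\ZZ(e_1-e_2)+\ZZ e_3\big).
\]
Spinors on them are antiperiodic along the three generators. For smooth real $\eta$ on either torus, $K=\ii gG_0\gamma_5\eta$ lies in the fourth Schatten class \cite{Si}. The renormalized determinant is
\begin{equation}\label{defV}
\eul^{-V(\eta)}={\det}_4(1+K)\,\eul^{-\frac12\langle\eta,\Pi\eta\rangle},\qquad
\langle\eta,\Pi\eta\rangle=\frac12\iint\varsigma(x-y)(\eta(x)-\eta(y))^2\Id x\Id y,
\end{equation}
where $\varsigma(x)=g^2\tr[G_0(x,0)G_0(x,0)^*]\le C|x|^{-4}\eul^{-M|x|/2}$.

Functions on the lattice $a\ZZ^3$ are identified with functions that are constant on the \emph{cells}, the cubes of side $a$ centered at the sites. Jumps make \eqref{defV} diverge, so we switch the coupling off in thin layers. Let $a'=\exp(-\ln^2a)$. Fix a smooth $\rho:\RR^3\to[0,1]$ with all symmetries of the lattice and $|\nabla\rho|\le C/a'$, which vanishes within distance $a'$ of the faces of the cells and equals $1$ beyond distance $2a'$. The \emph{cutoff Yukawa measure} is the probability measure on lattice functions with density proportional to $\eul^{-\mc A}$, where
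\begin{equation}\label{action}
\mc A(\phi)=\tfrac12\|\nabla_a\phi\|_2^2+\tfrac12(m^2-\delta_a)\|\phi\|_2^2-h\textstyle\int\phi+V(\rho\phi).
\end{equation}
Here $\nabla_a$ is the nearest neighbor gradient. The counterterm $\delta_a=\lim_{L\to\infty}\delta_{a,L}$ is defined in \eqref{defdelta}. It depends only on $a,g,M$, and $|\delta_a|\le C/a$.

\section{Main results}\label{sec:main}

\subsection{The Dirac propagator in a rough potential}\label{ssec:prop}

The boson field will have regularity just below $-\frac12$, so we first extend $G_\eta$ to such potentials. Fix $\chi\in C_0^\infty(B_4)$ with $\chi=1$ on $B_3$, and put $[\eta]=\|\chi\eta\|_{C^{-\kappa}}$. Let $\mathscr P$ be the space of Fourier transforms of smooth functions supported in $[-1,1]$.

\begin{prop}\label{prop:kernel}
There are $\kappa\in(0.5,0.51)$ and $d\in\mathbb N$ with the following property. For $\Phi\in\mathscr P$ and bounded real $\eta$, the operator $\Phi(D_\eta)$ has a continuous kernel which vanishes for $|x-y|>1$. Its restriction $\Gamma_\Phi(\eta)$ to $B_2\times B_2$ depends only on $\chi\eta$ and is smooth in $\eta$. For all constants $\beta\in\RR$ and $0\le l\le5$,
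\[
\|\Gamma^{(l)}_\Phi(\beta+\eta)(\eta_1,\dots,\eta_l)\|_{C^{1/4}}\le C_\Phi\,\beta_*^{1/80}(1+[\eta])^d\,[\eta_1]\cdots[\eta_l].
\]
The constant $C_\Phi$ is uniform on bounded subsets of $\mathscr P$.
\end{prop}

\begin{proof}
See Section~\ref{sec:dirac}.
\end{proof}

Let $F$ be the Fourier transform of a smooth even probability density supported in $[-\frac12,\frac12]$. For $0<r\le1$ put
\[
F_r(\lambda)=\frac{F(r\lambda)}{F(\ii rM)},\qquad G^r_\eta=F_r(D_\eta)G_\eta F_r(D_\eta),\qquad
\Phi_r(r\lambda)=-\frac{\partial_rF_r(\lambda)^2}{\ii\lambda+M}.
\]
Since $F_r(\ii M)=1$, the last numerator vanishes at the pole. By the Paley--Wiener theorem the $\Phi_r$ with $r\le1$ and $M\le M_0$ form a bounded subset of $\mathscr P$. Writing $\Gamma_r=\Gamma_{\Phi_r}$, we find by scaling that
\begin{equation}\label{decomp}
G_\eta(x,y)=G^1_\eta(x,y)+\int_{\min\{|x-y|,1\}}^1\Gamma_r(\eta_{x,r})\Big(0,\frac{y-x}r\Big)\frac{\mathrm{d}r}{r^3},\qquad x\ne y.
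\end{equation}
Moreover,
\begin{equation}\label{G1}
|G^1_\eta(x,y)|\le CM^{-1}\|\Gamma_{F_1}(\eta_{x,1})\|_\infty\|\Gamma_{F_1}(\eta_{y,1})\|_\infty .
\end{equation}
Both formulas also hold on the tori. Truncating $G_\eta=\int_0^\infty\eul^{-Mt-\ii tD_\eta}\Id t$ at $t=R$ changes $G_\eta^1(x,y)$ by at most $\eul^{-MR}$ times the right side of \eqref{G1}. After a dilation, the truncated operator is covered by Proposition~\ref{prop:kernel}.

Let $\mc C$ be the closure of the real smooth functions in $C^{-\kappa}_{\mathrm{loc}}(\RR^3)$. It follows that $G^r_\eta(x,y)$, and $G_\eta(x,y)$ for $x\neq y$, extend to continuous, Euclidean covariant functions of $(\eta,x,y)$ with $\eta\in\mc C$. On compact sets, $|x-y|^2|G_\eta(x,y)|$ is bounded by a polynomial in local norms of $\eta$. The propagators on the tori differ from those on $\RR^3$ by such a polynomial times $\eul^{-ML/4}$.

The regularized current, that is, the fermionic expectation of $\ii g\bar\psi\gamma_5\psi$ with smeared fields, is
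\[
I^\ve_\eta(x)=-\ii g\tr[\gamma_5G^\ve_\eta(x,x)].
\]
By \eqref{sym} it is real and odd in $\eta$.

\subsection{The Feynman--Kac formula and the axioms}

Given a probability measure $\nu$ on $\mc C$ with expectation $\EE$, we define Schwinger functions by the Feynman--Kac formula of Matthews and Salam (cf.\ \cite{Se}),
\begin{equation}\label{MS}
\big\langle A(\phi)\,\psi(u_1)\bar\psi(u_1')\cdots\psi(u_l)\bar\psi(u_l')\big\rangle
=\EE\Big[A(\phi)\det\Big(\iint u_i(x)^TG_\phi(x,y)u'_j(y)\Id x\Id y\Big)_{ij}\Big].
\end{equation}
They are extended antisymmetrically in the spinor fields, and vanish if the numbers of $\psi$'s and $\bar\psi$'s differ. For a cutoff measure we use the propagator $G_{\rho\phi}$ of the torus.

We write $b=\langle\phi(x)\rangle$ and $\xi=\phi-b$, and $\psi^\#$ for $\psi$ or $\bar\psi$. Put $\|f\|_{-1}=\|(-\Delta)^{-1/2}f\|_2$ and $\|u\|_{1,2}=\int\|u(x_1,\cdot)\|_2\Id x_1$. The properties to be verified are:
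\begin{enumerate}
\item[(OS0)] $|\langle\xi(f_1)\cdots\xi(f_k)\psi^\#(u_1)\cdots\psi^\#(u_l)\rangle|\le2k^k\prod_i\|f_i\|_{-1}\prod_j\|u_j\|_{1,2}$.
\item[(OS1)] Covariance under translations and under $\mathrm{Spin}(3)$.
\item[(OS2)] $\langle(\Theta A)A\rangle\ge0$ for all polynomials $A$ in the fields in $\{x_1>0\}$. Here $\Theta$ is antilinear, reverses products, reflects $x_1$, and maps $\psi$ to $\bar\psi\gamma_1$ and $\bar\psi$ to $\gamma_1\psi$.
\end{enumerate}

\begin{thm}\label{thm:massive}
Let $g\ne0$, $M>0$ and $m^2,h\in\RR$. There is a Euclidean invariant probability measure $\nu$ on $\mc C$ with the following properties.
\begin{enumerate}
\item[(i)] It is the weak limit of an admissible sequence of cutoff Yukawa measures in the sense of Definition~\ref{def:adm}.
\item[(ii)] The Schwinger functions \eqref{MS} satisfy {\rm(OS0)--(OS2)}.
\item[(iii)] There are constants $c_\ve$, depending only on $\ve,g,M$, such that
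\[
I_\ren(f)=\lim_{\ve\downarrow0}\big(I^\ve_\phi(f)-c_\ve\phi(f)\big)
\]
exists in $L^2(\nu)$ for every real $f\in C_0^\infty(\RR^3)$. The field equation
\begin{equation}\label{SD}
\EE[\partial_fA]=\EE\Big[A\,\Big(\phi(-\Delta f+m^2f)-h\textstyle\int f+I_\ren(f)\Big)\Big]
\end{equation}
holds for all smooth functions $A$ of finitely many $\phi(f_i)$ with bounded gradient. Here $\partial_f$ is the derivative in direction $f$.
\end{enumerate}
\end{thm}

An admissible sequence has $a\to0$ and $L\to\infty$, and it includes a vanishing perturbation of the action. Like an infinitesimal magnetic field, this perturbation selects a state and leaves no trace in \eqref{SD}.

\begin{thm}\label{thm:scalar}
Let $g\neq0$ and $m^2,h\in\RR$. Along a sequence $M\downarrow0$, the Schwinger functions of Theorem~\ref{thm:massive} converge as tempered distributions, and their limits satisfy {\rm(OS0)--(OS2)}. The convergence defining $I_\ren(f)$ is uniform in $M\in(0,1]$.
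\end{thm}

\begin{proof}[Proof of Theorems~\ref{thm:massive} and~\ref{thm:scalar}]
See Sections~\ref{ssec:limit} and~\ref{ssec:uniform}, respectively.
\end{proof}

We take these limits as the Schwinger functions for $M=0$.

\begin{cor}
For all $g\neq0$, $M\ge0$ and $m^2,h\in\RR$, the Schwinger functions belong to a scalar field and a Dirac field on three-dimensional Minkowski space that satisfy the Wightman axioms, except possibly for uniqueness of the vacuum.
\end{cor}

\begin{proof}
This is the reconstruction theorem of \cite{OS}. Its hypotheses are covariance, reflection positivity, permutation (anti)symmetry and the growth condition (E0$''$). The latter asks for a bound on the $n$-point function by a power of $n!$ times a product of fixed Schwartz norms, and follows from (OS0). Clustering is needed only for uniqueness of the vacuum.
\end{proof}

For the general theory of decomposition into pure phases we refer to the literature quoted in \cite{Su}.

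\subsection{Short distance behavior and interaction}

The next theorem shows that neither field degenerates, and that $g$ can be read off from the limit.

\begin{thm}\label{thm:short}
Let $g\neq0$, $M\ge0$ and $m^2,h\in\RR$. There is a probability measure $\varrho$ on $[0,\infty)$ such that
\begin{equation}\label{KL}
\langle\xi(x)\xi(0)\rangle=\int\frac{\eul^{-s|x|}}{4\pi|x|}\Id\varrho(s).
\end{equation}
For $j=1,2,3$ and $f\in C_0^\infty(\RR^3\setminus\{0\})$ we have, as $x\to0$,
\begin{align}
\langle\bar\psi(0)\gamma_j\psi(x)\rangle&=-\frac{x_j}{\pi|x|^3}+O(|x|^{-3/2}),\label{two}\\
\langle\xi(f)\,\bar\psi(0)\ii\gamma_5\psi(x)\rangle&=-\frac g{\pi|x|}\langle\xi(f)\xi(0)\rangle+O(|x|^{-1/2}).\label{three}
\end{align}
In particular the truncated three-point function does not vanish identically at distinct points, and the fields are not generalized free fields.
\end{thm}

\subsection{Symmetry breaking}

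\begin{thm}\label{thm:ssb}
Given $g\ne0$ and $M_0>0$, there is $C>0$ such that $|\langle\phi(x)\rangle|\ge1$ whenever $h=0$, $0\le M\le M_0$ and $m^2\le-C$. Thus the symmetry \eqref{chiral} is spontaneously broken.
\end{thm}

\begin{proof}[Proof of Theorems~\ref{thm:short} and~\ref{thm:ssb}]
See Section~\ref{ssec:short}.
\end{proof}

\section{Proof of the main results}\label{sec:proof}

\subsection{Definitions and main ingredients for the proof}

A \emph{gas} consists of a finite set $\ms V$ of species, activities $z_v>0$ and smooth functions $f_v:\RR\to[1,2]$ with bounded derivative for $v\in\ms V$, and a positive definite real symmetric matrix $\ms J$ on $\ms V$. Its configurations assign to each site an element $\omega_x\in\ms V\cup\{\emptyset\}$. Given $\phi$, they have the weight
\[
\prod_{x:\,\omega_x\ne\emptyset}z_{\omega_x}f_{\omega_x}(\phi(x))\prod_{\text{bonds }\{x,y\}}\eul^{\ms J(\omega_x,\omega_y)},\qquad\ms J(\emptyset,\cdot)=\ms J(\cdot,\emptyset)=0.
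\]
We multiply $\eul^{-\mc A}$ by the weights of finitely many gases. Summing over their configurations adds a term $\Psi(\phi)$ to $\mc A$. The gases are \emph{weak} if $|\Psi|\le|\TT|$ and $|\partial\Psi/\partial\phi(x)|\le a^4$ on all our tori $\TT$. This holds when the activities are small enough.

\begin{prop}\label{prop:cutoff}
Consider a cutoff Yukawa measure with weak gases. The matrices $\ms J$ may depend on the direction of the bond, provided that on $\TT_L'$ they agree for $e_1$ and $e_2$.
\begin{enumerate}
\item[(i)] On $\TT_L$, reflection positivity holds, with fermions included, in the planes $x_j\in a(\ZZ+\frac12)$. On $\TT_L'$ it holds in the planes $x_1\pm x_2\in a\ZZ$ and $x_3\in a(\ZZ+\frac12)$.
\item[(ii)] On $\TT_L$, let $f$ be a complex lattice function of mean zero. Let $\psi^\#(t,u)$ denote the field at $x_1=t$ smeared with $u(x_2,x_3)$. If all $t_i\in a(\ZZ+\frac12)$, and no $\psi$ has the same time as a $\bar\psi$, then
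\[
\Big|\Big\langle\eul^{\phi(f)}\prod_i\psi^\#(t_i,u_i)\Big\rangle\Big|\le\exp\Big(\tfrac12\|(-\Delta_a)^{-1/2}\operatorname{Re}f\|_2^2\Big)\prod_i\|u_i\|_2 .
\]
\item[(iii)] On both tori, $\|\phi(0)\|_{(q)}\le C_qa^{-c}$ for all $q<\infty$. Here the constants may depend, locally uniformly, on $g,M,m^2,h$, but not on $a$, $L$ or the gases.
\end{enumerate}
\end{prop}

\begin{defn}\label{def:adm}
Let $a_n\to0$, $L_n\to\infty$ and $h_n\to h$, and choose weak gases for each $n$. Let $\mu_n$ and $\mu_n'$ be the resulting laws of the periodically extended field $\phi$ on $\TT_{L_n}$ and $\TT'_{L_n}$. The sequence $(\mu_n)$ is \emph{admissible} if $\delta_{a_n,L_n}-\delta_{a_n}\to0$ and the following two conditions hold.
\begin{enumerate}
\item[(a)] The average $\bar\phi$ of $\phi$ over the torus satisfies $\|\bar\phi-\EE\bar\phi\|_{(q)}\to0$ under $\mu_n$, for every $q<\infty$.
\item[(b)] $|\mu_n(A)-\mu_n'(A)|\le1/n$ for all functions $A$ of $\phi|_{B_n}$ that are bounded by $1$ and $1$-Lipschitz for the supremum norm.
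\end{enumerate}
\end{defn}

\begin{prop}\label{prop:adm}
Admissible sequences exist.
\end{prop}

In the next proposition $p=\frac72$, and $f_\ell=\ell^{-3}f(\cdot/\ell)$.

\begin{prop}\label{prop:UV}
Along an admissible sequence, $\phi$ and $\rho\phi$ are tight in $\mc C$, their local norms have bounded moments of all orders, and their difference tends to $0$ in probability. Every limit point $\nu$ satisfies Theorem~\ref{thm:massive}(iii). With
\[
\mc B=1+|m^2|b_*+|h|+\|I^1_\phi(0)\|_{(p)}
\]
we have, under $\nu$ and for $r,\ell\le1$ and $\ve b_*\le1$,
\begin{gather}
b^2\le C\mc B,\qquad\|[\xi_{x,r}]\|_{(q)}\le C_qr^{1/2},\label{UV1}\\
\|I_\ren(f_\ell)\|_{(2)}\le C_f(b_*^2\ell^{-8/5}+\mc B),\qquad
\|I^\ve_\phi(f)-c_\ve\phi(f)-I_\ren(f)\|_{(2)}\le C_f\mc B^2\ve^{1/25}.\label{UV2}
\end{gather}
\end{prop}

\begin{prop}\label{prop:rot}
Let $\xi$ be a random real distribution on $\RR^3$ whose law is invariant under translations and the symmetries of the cube. Assume reflection positivity in the nine planes $x_i=0$ and $x_i=\pm x_j$, and assume $\EE\eul^{\xi(f)}\le\eul^{\|f\|_{-1}^2/2}$ for real $f$. Then the law of $\xi$ is $O(3)$-invariant.
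\end{prop}

Propositions~\ref{prop:cutoff}, \ref{prop:UV}, \ref{prop:adm} and~\ref{prop:rot} are proved in Sections~\ref{sec:cutoff}, \ref{sec:current}, \ref{sec:diag} and~\ref{sec:rot}, in this order.

\subsection{Removal of the cutoffs}\label{ssec:limit}

\begin{proof}[Proof of Theorem~\ref{thm:massive}]
By Propositions~\ref{prop:adm} and~\ref{prop:UV}, some admissible sequence converges to a measure $\nu$ satisfying (iii). The moment bounds and the continuity properties in Section~\ref{ssec:prop} show that the cutoff Schwinger functions converge to \eqref{MS}. So (OS2) follows from Proposition~\ref{prop:cutoff}(i).

Approximate the $x_1$-integrals in $\psi(u)$ and $\bar\psi(u)$ by Riemann sums over $a(2\ZZ+\frac12)$ and $a(2\ZZ-\frac12)$, respectively. The error vanishes in the limit, because the propagator is continuous off the diagonal and $O(|x-y|^{-2})$. We apply Proposition~\ref{prop:cutoff}(ii) to the cell averages of $f$ minus their mean. By Definition~\ref{def:adm}(a) the limit is
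\begin{equation}\label{GD}
\Big|\Big\langle\eul^{\xi(f)}\prod_j\psi^\#(u_j)\Big\rangle\Big|\le\eul^{\|\operatorname{Re}f\|_{-1}^2/2}\prod_j\|u_j\|_{1,2}.
\end{equation}
The required uniform integrability follows from the same proposition applied to $2f$. Cauchy's estimate for $f=\sum z_if_i$ with $|z_i|=1/(k\|f_i\|_{-1})$ yields (OS0).

The measure $\nu$ is invariant under translations and the symmetries of the cube, and reflection positive in the coordinate planes. By Definition~\ref{def:adm}(b) it inherits reflection positivity in the plane $x_1=x_2$ from the $\mu_n'$. By cubic symmetry it is reflection positive in all nine planes. Proposition~\ref{prop:rot} shows that $\nu$ is $O(3)$-invariant. Since $G_\phi$ is a covariant function of $\phi$, (OS1) follows.
\end{proof}

\subsection{Bounds uniform in the fermion mass}\label{ssec:uniform}

Let $G^-=-\ii D_\phi(D_\phi^2+M^2)^{-1}$ be the part of $G_\phi$ that anticommutes with $\gamma_4$, and let $\ms G$ be the corresponding part of $G^1_\phi$. Only these parts contribute to traces against $\gamma_1,\gamma_2,\gamma_3,\gamma_5$. Operator relations below are derived for bounded potentials and extend to $\mc C$ by continuity.

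\begin{lem}\label{lem:IR}
Under $\nu$ we have $\sup_{x,y}\|\ms G(x,y)\|_{(p)}\le Cb_*$.
\end{lem}

\begin{proof}
\emph{Step 1: Smeared propagators.}
Let $\vp,\vp'$ be real $L^2$-functions, each supported in a unit cube. Let $G_E$ be the compression of $G_\phi$ to $E=\operatorname{span}\{\vp,\vp'\}\otimes\CC^4$. The number $\det(1+G_E)$ is the sum of the principal minors of $G_E$. Unit vectors $u\in E$ satisfy $\|u\|_{1,2}\le\sqrt2$, so \eqref{GD} gives $\EE\det(1+G_E)\le3^8$.

With $\ms d=\sigma\cdot\nabla+g\phi$ we have
\[
\ii D_\phi+M=\begin{pmatrix}M&\ms d\\-\ms d^*&M\end{pmatrix},\qquad
1+G_E=\begin{pmatrix}\ms A&\ms B\\-\ms B^*&\ms A'\end{pmatrix},
\]
where $\ms A,\ms A'\ge1$ and $\ms B$ is the compression of $-\ms d(\ms d^*\ms d+M^2)^{-1}$. The determinant of $1+G_E$ equals $\det\ms A\det(\ms A'+\ms B^*\ms A^{-1}\ms B)$. It increases with $\ms A'$, and likewise with $\ms A$, so it is at least $\det(1+\ms B^*\ms B)$.

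The operator $\sigma_2\ms d$ is antisymmetric under transposition. Hence so is $\sigma_2\ms B$, and its non-zero singular values come in pairs. Thus $\det(1+G_E)\ge\|\ms B\|^4$. Furthermore $\|G^--\ms G\|\le C$, because $1-F_1^2$ is divisible by $\lambda^2+M^2$. We conclude that
\begin{equation}\label{L4}
\|\langle\vp,\ms G\vp'\rangle\|_{(4)}\le C\|\vp\|_2\|\vp'\|_2 .
\end{equation}

\emph{Step 2: Pointwise bound.}
For $x,y\in\ZZ^3$ let $S_{xy}$ be the supremum of $|\ms G|$ over the product of the unit cubes centered at $x$ and $y$. Put $\Xi_x=1+\|\Gamma_{F_1}(\phi_{x,1})\|_{C^{1/4}}$. Proposition~\ref{prop:kernel} and \eqref{UV1} give $\|\Xi_x\|_{(q)}\le C_qb_*^{1/80}$. From
\[
\ms G=F_1(D_\phi)(G^--\ms G)F_1(D_\phi)+F_1(D_\phi)\,\ms G\,F_1(D_\phi)
\]
we see that the $C^{1/4}$-norm of $\ms G$ on this product is at most $C\Xi_x\Xi_y(1+\sum S_{x'y'})$. The sum runs over the $3^6$ pairs with $|x'-x|_\infty,|y'-y|_\infty\le1$.

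For dyadic $\ell\le1$ let $Y_\ell$ be the largest modulus of an average of $\ms G$ over a pair of dyadic subcubes of side $\ell$. By \eqref{L4}, $\|Y_\ell\|_{(4)}\le C\ell^{-9}$. So $Y=\sum_\ell\ell^{10}Y_\ell$ has $\|Y\|_{(4)}\le C$. For every $\ell$,
\[
S_{xy}\le C\ell^{1/4}\Xi_x\Xi_y\Big(1+\sum S_{x'y'}\Big)+\ell^{-10}Y.
\]
Choosing $\ell$ in dependence on $\Xi_x\Xi_y$, we obtain
\[
S_{xy}\le3^{-7}\Big(1+\sum S_{x'y'}\Big)+C(\Xi_x\Xi_y)^{40}Y.
\]
Since $p<4$, the last term has $L^p$-norm at most $Cb_*$. The number $\sup_{x,y}\|S_{xy}\|_{(p)}$ is finite because $M>0$. So the sum can be absorbed on the left.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:scalar}]
The lemma gives
\begin{equation}\label{Bbound}
\mc B\le C(1+|m^2|)b_*+|h|.
\end{equation}
By \eqref{UV1}, $b$ and $\mc B$ are therefore bounded uniformly in $M\le M_0$. Hence (OS0) yields a convergent subsequence, and (OS0)--(OS2) pass to the limit. The last assertion follows from \eqref{UV2}.
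\end{proof}

\subsection{Short distances and symmetry breaking}\label{ssec:short}

Fix a real $f\in C_0^\infty(\RR^3)\setminus\{0\}$ and put $s_\ell=\|\xi(f_\ell)\|_{(2)}\le C_f\ell^{-1/2}$. For $M>0$, equation \eqref{SD} with $A=\xi(f_\ell)$ reads
\begin{equation}\label{sumrule}
\ell^{-3}\|f\|_2^2=\langle\xi(f_\ell)\xi(-\Delta f_\ell)\rangle+m^2s_\ell^2+\EE[\xi(f_\ell)I_\ren(f_\ell)].
\end{equation}

\begin{proof}[Proof of Theorem~\ref{thm:short}]
All error bounds below are uniform in $0<M\le M_0$ and under translations. They therefore pass to the distributional limit $M\downarrow0$, which is real analytic at distinct points.

By (OS1), (OS2) and the bound $\langle\xi(f)^2\rangle\le\|f\|_{-1}^2$, the two-point function has a K\"all\'en--Lehmann representation \eqref{KL} with a finite measure $\varrho$ and no contact term. The first term on the right of \eqref{sumrule} is thus $\ell^{-3}\|f\|_2^2(\varrho([0,\infty))+o(1))$ as $\ell\downarrow0$. The other two are $O(\ell^{-21/10})$ by \eqref{UV2}. Hence $\varrho$ has mass $1$.

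By \eqref{decomp}, Lemma~\ref{lem:IR} and \eqref{UV1}, $G^-(x,0)$ differs in $L^2(\nu)$ from its value at $\phi=0$ by $O(1+\int_{|x|}^1r^{-5/2}\Id r)$. This proves \eqref{two}.

By \eqref{sym}, $\tr[\gamma_5\Gamma_r(\eta)]$ is odd in $\eta$, so linearizing it leaves a cubic remainder. Hence, in $L^2(\nu)$,
\[
\tr[\gamma_5G_\phi(x,0)]=\int_{|x|}^1\tr\big[\gamma_5\Gamma_r'(0)(\phi_{x,r})(0,-x/r)\big]\frac{\mathrm{d}r}{r^3}+O(|x|^{-1/2}).
\]
Multiplying by $\xi(f)$ and taking expectations replaces $\phi$ in the integral by $w(y)=\langle\xi(f)\xi(y)\rangle$. This function has a bounded gradient. Replacing it by the constant $w(0)$ costs $O(|\ln|x||)$. For a constant potential $\beta$, the symbol of $\tr[\gamma_5G_\beta]$ is
\begin{equation}\label{const}
-4\ii g\beta\,(k^2+g^2\beta^2+M^2)^{-1}.
\end{equation}
The integral with $w(0)$ is therefore $-\ii g\,w(0)/(\pi|x|)+O(1)$, which is \eqref{three}. For $f\ge0$, $f\ne0$, we have $w(0)>0$ by \eqref{KL}.
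\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:ssb}]
It suffices to treat $M>0$. Suppose that $m^2\le-1$ and $|b|\le1$. Then $\mc B\le C|m^2|$ by \eqref{Bbound}. Choose $\ell=|m^2|^{-2/5}$. Both $\xi(\Delta f_\ell)$ and $I_\ren(f_\ell)$ then have $L^2$-norm at most $C\ell^{-5/2}$. So \eqref{sumrule} gives $s_\ell>0$ and
\[
2|m^2|^{1/2}s_\ell\,\ell^{-3/2}\|f\|_2\le\ell^{-3}\|f\|_2^2+|m^2|s_\ell^2\le Cs_\ell\,\ell^{-5/2}.
\]
Thus $|m^2|^{1/10}\le C$.
\end{proof}

\section{Dirac operators with rough potentials}\label{sec:dirac}

\begin{proof}[Proof of Proposition~\ref{prop:kernel}]
The group $\eul^{-\ii tD_\eta}$ propagates at speed $1$. This gives the statements on supports, and it allows us to replace $\beta+\eta$ by $\beta+\chi\eta$. We write $\eta$ for $\chi\eta$ and $\|\eta\|$ for its norm in $C^{-\kappa}$, and we let $\eta$ be complex. Put $\theta=4\kappa-2$. Constants may depend on $\kappa\in(0.5,0.51)$.

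\emph{Step 1: The singular product.}
Let $W=g\gamma_5\eta$ and $S=(D_\beta-\ii)^{-1}$. The symbol of $S$ is $(\gamma\cdot k+g\beta\gamma_5+\ii)/(k^2+g^2\beta^2+1)$. Let $\Delta_j$, $j\ge0$, be radial Littlewood--Paley blocks. The kernel of $S_j=\Delta_jS$ splits into an odd and an even part with
\[
\|S_j^{\rm o}\|_1+2^j\||x|S_j^{\rm o}\|_1\le C2^{-j},\qquad
\|S_j^{\rm e}\|_1\le\frac{C\beta_*}{4^j+\beta_*^2}\le C2^{-j}\min\{1,\beta_*^\theta2^{-\theta j}\}.
\]
Fix $q\in[2,\infty]$ and write $B^s=B^s_{q,\infty}$. On $L^q$ we have $\|\Delta_iW\Delta_l\|\le C\|\eta\|2^{\kappa\bar l}$ with $\bar l=\max\{i,l\}$, because higher frequencies of $\eta$ do not contribute. Put $W_\uparrow=\sum_{i>l+3}\Delta_iW\Delta_l$ and $W_\downarrow=W-W_\uparrow$. Then
\[
W_\uparrow:B^s\to B^{-\kappa}\quad(s>0),\qquad W_\downarrow:B^s\to B^{s-\kappa}\quad(s>\kappa)
\]
have norms at most $C\|\eta\|$. We claim that
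\begin{equation}\label{res}
\|W_\downarrow SW_\uparrow\|_{B^s\to B^{1-2\kappa}}\le C\beta_*^\theta\|\eta\|^2,\qquad s>2\kappa-1.
\end{equation}

This operator is the sum over $i,j,l$ of $\Delta_iW\Delta_{\ge i-3}S_j\Delta_{>l+3}W\Delta_l$. The terms with $j<\bar l-5$ vanish. Those with $|j-\bar l|\le5$ have norm at most $C\|\eta\|^22^{(2\kappa-1)\bar l}$. For $j>\bar l+5$ the term is $\Delta_iWS_jW\Delta_l$, and in it $\eta$ may be replaced by $\eta_j=\Delta_{\le j+3}\eta$, for which $\|\eta_j\|_\infty\le C\|\eta\|2^{\kappa j}$. The even part of $S_j$ contributes at most $C\beta_*^\theta\|\eta\|^22^{(2\kappa-1-\theta)j}$. For the odd part put $\tilde S=\gamma_5S_j^{\rm o}\gamma_5$. Exchanging $x$ and $y$ gives
\begin{multline*}
\iint\eta_j(x)\eta_j(y)\,u(x)^*\tilde S(x-y)u'(y)\Id x\Id y\\
=\frac12\iint\eta_j(x)\eta_j(y)\big(u(x)^*\tilde S(x-y)u'(y)-u(y)^*\tilde S(x-y)u'(x)\big)\Id x\Id y.
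\end{multline*}
This is bounded by $\|\eta_j\|_\infty^2\||x|\tilde S\|_1(\|\nabla u\|_{q'}\|u'\|_q+\|u\|_{q'}\|\nabla u'\|_q)$. By Bernstein's inequality the odd part contributes at most $C\|\eta\|^22^{(2\kappa-2)j+\bar l}$. The sum over all $j$ is thus at most $C\beta_*^\theta\|\eta\|^22^{(2\kappa-1)\bar l}$, which implies \eqref{res}.

\emph{Step 2: Small potentials.}
For $f\in L^q$ consider the system
\[
u=v-SW_\uparrow u,\qquad v=S\big(f-W_\downarrow v+W_\downarrow SW_\uparrow u\big),\qquad(u,v)\in B^{1-\kappa}\times B^{2-2\kappa}.
\]
The operator $S$ gains one derivative, uniformly in $\beta$. If $\beta_*^{\theta/2}\|\eta\|\le c$, Step~1 shows that a Neumann series solves the system. The solution $u=R(\eta)f$ is analytic in $\eta$ and satisfies $u=S(f-Wu)$. So $R(\eta)=(D_{\beta+\eta}-\ii)^{-1}$ for real $\eta$. By Besov embeddings, $R(\eta)$ is bounded along the chain
\[
L^2\to L^{8/3}\to L^4\to L^8\to L^\infty\to C^{1/4}.
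\]
The same holds with $-\ii$ in place of $\ii$, and hence for the adjoint.

\emph{Step 3: General potentials.}
Let $\eta_0$ be real and put $\mu=C(\beta_*^{\theta/2}(1+\|\eta_0\|))^3$ with $C$ large. Since $\|\mu^{-1}\eta(\cdot/\mu)\|\le C\mu^{\kappa-1}\|\eta\|$, a dilation reduces $R_\mu=(D_{\beta+\eta}-\ii\mu)^{-1}$ to Step~2 whenever $\|\eta-\eta_0\|\le1$. On this ball $R_\mu$ is analytic and bounded on $L^2$, and $R_\mu^5$ and its adjoint are bounded from $L^2$ to $C^{1/4}$. For every bounded operator $A$, the kernel of $R_\mu^5AR_\mu^5$ therefore has $C^{1/4}$-norm at most $C\|A\|$.

For $|\operatorname{Im}z|=1$ write $(D_{\beta+\eta}-z)^{-1}=R_\mu(1-(z-\ii\mu)R_\mu)^{-1}$. At $\eta_0$ the last inverse has norm at most $C(|z|+\mu)$, by selfadjointness. This bound persists for $\|\eta-\eta_0\|\le c(|z|+\mu)^{-2}$. By Cauchy's estimates, the $l$-th derivative of the resolvent at $\eta_0$ is at most $C(|z|+\mu)^{2l+1}$. Now
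\[
\Phi(D_{\beta+\eta})=\frac1{2\pi\ii}\oint_{|\operatorname{Im}z|=1}\Phi(z)(z-\ii\mu)^{10}R_\mu^5(z-D_{\beta+\eta})^{-1}R_\mu^5\Id z,
\]
and $\Phi$ decays rapidly on the contour. So the kernel and its first five derivatives at $\eta_0$ are bounded by $C_\Phi\mu^{21}$. We take $d=63$ and choose $\kappa$ such that $32\theta\le1/80$.
\end{proof}

\section{The model with cutoffs}\label{sec:cutoff}

\subsection{Feynman--Kac formula for the determinant}

Let the unit vector $e$ point along a generator of the torus $\TT$, and call $t=e\cdot x$ time. Let $\varpi$ be the Fourier multiplier $\varpi_0(|k_\perp|/\Lambda)$ in the directions orthogonal to $e$. Here $\varpi_0$ is smooth, decreasing, compactly supported and equal to $1$ near $0$. The operator $K_\Lambda=\varpi^2K$ is Hilbert--Schmidt. Put
\[
\eul^{-V_\Lambda(\eta)}={\det}_2(1+K_\Lambda)\,\eul^{-\frac12\Tr K_\Lambda K_\Lambda^*}.
\]
The second factor is a mass counterterm, since $\Tr K_\Lambda K_\Lambda^*$ is a multiple of $\|\eta\|_2^2$. The first is the determinant for the Dirac operator with potential $\varpi\eta\varpi$. It never vanishes, and its logarithmic derivative is real by \eqref{sym}. So it is positive.

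\begin{lem}\label{lem:det}
We have $V_\Lambda(\eta)\to V(\eta)$ as $\Lambda\to\infty$. With $s=\|\eta\|_2^2/|\TT|$ and $H(x)=x-\ln(1+x)$,
\begin{equation}\label{coercive}
V_\Lambda(\eta)\ge2\sum_kH\Big(\frac{g^2\varpi(k)^4s}{k^2+M^2}\Big),\qquad V(\eta)\ge|\TT|(cs^{3/2}-C),
\end{equation}
where $k$ runs over the antiperiodic momenta.
\end{lem}

\begin{proof}
We have $K_\Lambda\to K$ in the fourth Schatten class, and $\Tr K_\Lambda^3=0$ by \eqref{sym}. The symbol $\hat s$ of $\varpi^2G_0$ satisfies $\gamma_5\hat s\gamma_5=\hat s^*$. Hence $\Tr K_\Lambda^2+\Tr K_\Lambda K_\Lambda^*$ is the quadratic form in $\eta$ with symbol
\[
\frac{g^2}{2|\TT|}\sum_{k'}\tr|\hat s(k'+k)-\hat s(k')|^2.
\]
This is $O(k^2)$ uniformly in $\Lambda$, and the increments of $\varpi$ contribute $O(1/\Lambda)$ for fixed $k$. By Parseval's identity the limit is the symbol of $\Pi$. This proves the convergence.

With $X=K_\Lambda+K_\Lambda^*+K_\Lambda K_\Lambda^*$, the product rule for $\det_2$ gives $2V_\Lambda=\Tr H(X)$. The function $H$ is convex and non-negative. Jensen's inequality in the basis of plane waves, and then in the spinor index, gives the first bound in \eqref{coercive}, because $\tr[\hat s\gamma_5]=0$. For the second, keep only the momenta with $k^2+M^2\le g^2s$.
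\end{proof}

Write $\gamma_e=\gamma\cdot e$. For the potential $\varpi\eta\varpi$ we have $\ii D+M=\gamma_e(\partial_t+\mathfrak h(t))$, where
\[
\mathfrak h(t)=\gamma_e\big(\gamma\cdot\nabla_\perp+M+\ii g\gamma_5\varpi\eta(t)\varpi\big)
\]
is selfadjoint. Restrict $\mathfrak h(t)$ to finitely many spatial momenta, including the support of $\varpi$. Let $\ms U(\eta)$ be the time ordered exponential of $-\int\mathrm{d}\Gamma(\mathfrak h(t))\Id t$ over one period, on the finite-dimensional fermionic Fock space $\mc F$.

We use the standard determinant formula for such traces \cite{BSS}. It states that $\Tr\ms U(\eta)/\Tr\ms U(0)=\det_2(1+K_\Lambda)$, and that time ordered insertions of the annihilation operators $\psi$ and of $\bar\psi=\psi^*\gamma_e$ multiply the trace by the determinant of the corresponding antiperiodic propagators. No linear term occurs, since $\tr[\gamma_5G_0]=0$. The anticommutation relations give $\|\psi^\#(u)\|=\|u\|_2$.

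As $\Lambda\to\infty$, the propagators converge to $G_\eta$ by the resolvent identity. This includes sharp, distinct times, because $G_0(\delta_t\otimes u)\in L^2$. By \eqref{coercive}, for any prescribed $c'$ we have $V_\Lambda(\rho\phi)\ge c'\|\phi\|_2^2-\mathrm{const}$ for all large $\Lambda$. So the limit commutes with the integration over $\phi$.

\subsection{Reflection positivity and Gaussian domination}

We recall the chessboard estimate \cite{FILS}. Suppose a torus is cut into $N$ congruent blocks, an even number in each direction, by planes of reflection positivity. If $A_i\ge0$ depends on the $i$-th closed block, then $\EE\prod_iA_i\le\prod_i(\EE\tilde A_i)^{1/N}$, where $\tilde A_i$ is the product of the $N$ reflected copies of $A_i$.

\begin{proof}[Proof of Proposition~\ref{prop:cutoff}]
(i) Choose $e$ normal to the plane and work at finite $\Lambda$. Reflection turns the evolution operator over one half of the torus, insertions included, into its adjoint. The fermionic trace is therefore a Hilbert--Schmidt scalar product of contributions from the two halves. Each bond crossing a plane $x_j\in a(\ZZ+\frac12)$ carries the kernel $\exp(-\frac a2(\phi-\phi')^2+\sum\ms J(\omega,\omega'))$, which is positive semidefinite by Schur's theorem. No bond crosses a diagonal plane, and the cells it cuts are centered on it. In that case we condition on the variables on the plane and its antipode. This proves (i).

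(ii) Let $Z(v)$ be the partition function with $\nabla_a\phi$ replaced by $\nabla_a(\phi-v)$. Choose $v$ with $-\Delta_av=\operatorname{Re}f$. Completing the square replaces $\eul^{\phi(\operatorname{Re}f)}$ by this shift, times the exponential factor in the claim.

Take $e=e_1$ and $N=L/a$. We work on the $L^2$-space of $\mc F$-valued functions of the configuration in one layer of cells. The bonds between two layers define a positive operator $\ms k$, which commutes with translations of $\phi$ and with the fermion operators. All remaining factors of the $j$-th layer form a multiplication operator $\ms W_j$. It is positive, since $\rho\phi$ is symmetric in time within a layer. The unnormalized expectation is a trace
\[
\pm\Tr\prod_{j=1}^N\big(A_j\,\ms k^{1/2}\ms W_j^{1/2}\,A_j'\,\ms W_j^{1/2}\ms k^{1/2}\big).
\]
Here $A_j'$ is a phase coming from $\operatorname{Im}f$, and $A_j$ is a unitary translation times the fermion operators at that time. H\"older's inequality for Schatten norms bounds the trace by
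\[
\prod_i\|u_i\|_2\prod_j\big(\Tr(\ms k^{1/2}\ms W_j\ms k^{1/2})^N\big)^{1/N}=\prod_i\|u_i\|_2\prod_jZ(v_j)^{1/N},
\]
where $v_j$ is the time independent function that agrees with $v$ on layer $j$. Now let $\Lambda\to\infty$. Applying the same bound without insertions in the directions $e_2$ and $e_3$ reduces $v_j$ to constants. Hence $Z(v_j)\le Z(0)$.

(iii) By \eqref{coercive}, $\int\eul^{\|\phi\|_2^2-\mc A-\Psi}\Id\phi\le\exp(|\TT|Ca^{-c})$. If $\|\phi\|_\infty\le M/(2|g|)$, then $\|K\|\le\frac12$ and $|\ln\det_4(1+K)|\le C\Tr|K|^4\le C|\TT|$. Also $\langle\rho\phi,\Pi\rho\phi\rangle\le Ca^{-2}\|\phi\|_2^2$, by the proof of Lemma~\ref{lem:lin}(ii) below. So $Z(0)\ge\exp(-|\TT|Ca^{-c})$. The chessboard estimate now gives $\EE\exp(a^3\phi(0)^2/4)\le\exp(Ca^{-c})$ on both tori. The factor $\frac14$ accounts for the four blocks that share a site of $\TT_L'$.
\end{proof}

\section{Discussion of the current}\label{sec:current}

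This section proves Proposition~\ref{prop:UV}. We consider a late member of an admissible sequence and mostly omit the index $n$. We write $b=\EE\phi(0)$ and $\xi=\phi-b$. No bound on $b$ uniform in $a$ is known yet.

\subsection{The gradient of the action}

Put $j_r(\eta)=-\ii g\tr[\gamma_5\Gamma_r(\eta)(0,0)]$. This is a real, odd function of $\eta$, and
\begin{equation}\label{Ieps}
I^\ve_\eta(x)=I^1_\eta(x)+\int_\ve^1j_r(\eta_{x,r})\frac{\mathrm{d}r}{r^3}.
\end{equation}
Let $\tilde j_r=j_r-j_r'(0)$ be the nonlinear part, and let $T_r=\frac16j_r'''(0)$. Proposition~\ref{prop:kernel} gives
\begin{equation}\label{Taylor}
|T_r(\eta_1,\eta_2,\eta_3)|\le C[\eta_1][\eta_2][\eta_3],\qquad
|\tilde j_r(\eta)-T_r(\eta,\eta,\eta)|\le C[\eta]^5(1+[\eta])^d.
\end{equation}
Let $\dot I^\ve$ be the derivative of $\eta\mapsto I^\ve_\eta$ at $0$. It is a convolution operator, and we denote such operators and their symbols by the same letter. Let $\ms Q$ denote averaging over cells, and put $\pi_{a,L}=\langle\rho,\Pi\rho\rangle/|\TT|$, so that $0\le\pi_{a,L}\le C/a$.

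\begin{lem}\label{lem:lin}
\begin{enumerate}
\item[(i)] On both tori, $\nabla V(\eta)=(\Pi-\dot I^1)\eta+I^1_\eta+\int_0^1r^{-3}\tilde j_r(\eta_{\cdot,r})\Id r$.
\item[(ii)] The lattice operator $\Sigma=\ms Q\rho(\Pi-\dot I^1)\rho-\pi_{a,L}$ satisfies $|\Sigma(k)|\le C(1+|k|)^{11/10}$. As $a\to0$ and $L\to\infty$, its symbol converges locally uniformly to that of $\Pi-\dot I^1$ on $\RR^3$.
\item[(iii)] On $\RR^3$ we have $|\Pi(k)-\dot I^\ve(k)+\dot I^\ve(0)|\le C\ve k^2$.
\end{enumerate}
\end{lem}

\begin{proof}
(i) The derivative of $-\ln\det_4(1+K)$ in direction $f$ is $-\ii g\Tr[\gamma_5f\mc R]$. Here $\mc R=-K^3G_\eta$ is $G_\eta$ minus its second order Taylor polynomial, and it is trace class. By \eqref{decomp} and $[\eta_{x,r}]\le Cr\|\eta\|_\infty$, it has a continuous kernel. So the trace is the integral over the diagonal. The terms of even order drop out by oddness.

(ii) For lattice functions $f$,
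\[
\langle\rho f,\Pi\rho f\rangle=\pi_{a,L}\|f\|_2^2+\frac12\iint\varsigma(x-y)\rho(x)\rho(y)(f(x)-f(y))^2\Id x\Id y.
\]
In the symbol of the last form, the region $|x-y|>a$ contributes at most $C\int|z|^{-4}\min\{1,k^2z^2\}\Id z\le C|k|$, and this part converges to $\Pi(k)$. In the remaining region, $x$ and $y$ must lie in different cells, so $|x-y|\ge a'$. For given $z=x-y$ this happens for a fraction $O(|z|/a)$ of all $x$. The contribution is at most $Ck^2a\ln(a/a')$, which is $O(|k|^{11/10})$ for $|k|\le C/a$ and tends to $0$ for fixed $k$.

Differentiating the three factors of $G^1_\eta$ gives
\[
|\dot I^1\eta(0)|\le C[\eta]+C\int(1+|z|)^{-4}|\eta(z)|\Id z.
\]
So the symbol of $\ms Q\rho\dot I^1\rho$ is bounded and converges.

(iii) By rotation invariance, $|j_r'(0)(\eul^{\ii rk\cdot}-1)|\le C\min\{1,r^2k^2\}$. By \eqref{Ieps}, $\dot I^\ve(k)-\dot I^\ve(0)$ thus converges, with error $C\ve k^2$, to an even function which is $O(1+|k|)$. If $\eta$ vanishes near $0$, then $\dot I^\ve\eta(0)\to-\int\varsigma\eta=\Pi\eta(0)$. So the limit differs from $\Pi(k)$ by a polynomial. This polynomial is even, is $O(1+|k|)$, and vanishes at $0$. Hence it is zero.
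\end{proof}

Let $X$ be the centered Gaussian lattice field on $\TT_L$ with covariance $(1-\Delta_a)^{-1}$. Proposition~\ref{prop:cutoff}(ii), Definition~\ref{def:adm}(a) and the discrete Sobolev inequality give
\begin{equation}\label{apriori}
\|\xi(f)\|_{(q)}\le C_q\Big(\|(-\Delta_a)^{-1/2}(\ms Qf-\bar f)\|_2+\Big|\int f\Big|\Big)\le C_q(\|f\|_{6/5}+\|f\|_1),
\end{equation}
where $\bar f$ is the mean of $f$. The same bound holds for $X$. We apply it to Littlewood--Paley blocks and use Besov embeddings, or to single cells if $r<a$. For $r\le1$ this yields
\begin{equation}\label{size}
\|[\xi_{x,r}]\|_{(q)}+\|[X_{x,r}]\|_{(q)}\le C_qr^{1/2}\min\{1,r/a\}^{1/2},
\end{equation}
and the same with any exponent larger than $\frac12$ in place of $\kappa$. We now define the counterterm:
\begin{equation}\label{defdelta}
\epsilon_r(x)=r^{-1}\EE T_r(X_{x,r},X_{x,r},1),\qquad\bar\epsilon_r=\ms Q\epsilon_r,\qquad
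\delta_{a,L}=\pi_{a,L}+3\int_0^1\bar\epsilon_r\frac{\mathrm{d}r}r.
\end{equation}
The function $\bar\epsilon_r$ is constant, with $|\bar\epsilon_r|\le C\min\{1,r/a\}$. The limit $L\to\infty$ exists by dominated convergence.

Write the $L^2$-gradient of $\mc A+\Psi$ as $-\Delta_a\phi+J$. We claim that
\begin{equation}\label{J}
J=m_n^2\phi-h_n+\Sigma\phi+\ms Q\rho I^1_{\rho\phi}+\ms Q\int_0^1N_r\Id r+o(1),\qquad
N_r(x)=\frac{\tilde j_r(\phi_{x,r})}{r^3}-\frac{3\bar\epsilon_r}r\phi(x).
\end{equation}
Here $m_n^2=m^2+\delta_{a,L}-\delta_a\to m^2$, and $o(1)$ refers to $\|\cdot\|_{(q)}$ at a site. The gases contribute $O(a)$. By Lemma~\ref{lem:lin}(i), it remains to remove $\rho$ from the nonlinear terms. Since $L^6\subset C^{-1/2}$, the difference $r^{-3}|\tilde j_r((\rho\phi)_{x,r})-\tilde j_r(\phi_{x,r})|$ is at most a polynomial in $\sup_{x+B_4}|\phi|$ times $\min\{1,a'/r+a'/a\}^{1/6}$. By Proposition~\ref{prop:cutoff}(iii), the moments of this polynomial are bounded by powers of $1/a$, whereas $a'$ is smaller than any power of $a$. The outer factor $\rho$ is removed in the same way. The same argument shows that $[((1-\rho)\phi)_{x,1}]\to0$ in all $L^q$.

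\subsection{Gaussian estimates}

Put $\|f\|_*=\int\|f\|_{L^2(x+B_1)}\Id x$. This norm dominates $\|f\|_1$ and $\|f\|_2$ up to constants. Let
\[
Z_r(x)=\frac{T_r(X_{x,r},X_{x,r},1)}r-\epsilon_r(x),\qquad
Y_r(x)=\frac{T_r(X_{x,r},X_{x,r},X_{x,r})}{r^3}-\frac{3\bar\epsilon_r}rX(x).
\]

\begin{lem}\label{lem:gauss}
For lattice functions $f$ we have $\|Y_r(f)\|_{(q)}\le C_q\ln(2/r)\|f\|_*$. If $f$ is supported in a set of diameter $\ell$, then $\|Z_r(f)\|_{(q)}\le C_qr\ell^{1/2}\|f\|_2$.
\end{lem}

\begin{proof}
By hypercontractivity it suffices to take $q=2$. Put $R=r+a$. The Green function of $1-\Delta_a$ and its difference quotients of order $l\le2$ are $O(|x-y|^{-1-l})$. Multiply it by cutoff functions on scale $R$ around $x$ and $y$, where $|x-y|\ge100R$. The product has norm at most $CR/|x-y|$ in the discrete space $H^1\otimes H^1$. So the correlation coefficient of a linear functional of $X|_{x+B_{4r}}$ with one of $X|_{y+B_{4r}}$ is at most $CR/|x-y|$. On the $l$-th Wiener chaos this bound is raised to the power $l$.

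Together with \eqref{size}, this gives $|\EE Z_r(x)Z_r(y)|\le Cr^2|x-y|^{-2}$. It also bounds the covariance of the third chaos component of $Y_r$ by $C(r+|x-y|)^{-3}$. Young's inequality yields the asserted bounds for these two terms.

The first chaos component of $\ms QY_r$ is $3r^{-1}(\mc L-\bar\epsilon_r)X$. Here $\mc Lw$ is the cell average of $r^{-2}\EE T_r(X_{x,r},X_{x,r},w_{x,r})$. This is a lattice convolution with $\mc L1=\bar\epsilon_r$. Applying it to a plane wave, we find
\[
|\mc L(k)-\bar\epsilon_r|\le C\min\{1,r/a\}R|k|\le Cr|k|.
\]
So this component, tested with $f$, has $L^2$-norm at most $C\|f\|_2$.
\end{proof}

\subsection{The bound on a single scale}

Let $P_t=\eul^{t\Delta_a}$, with kernel $\ms p_t$, and put $\tn f=\|f\|_*+\|(1-\Delta_a)^{1/20}f\|_2$. We use the standard bounds
\[
\tn{\ms p_t}\le Ct^{-4/5}\quad(t\le1),\qquad
\|\ms p_t(x-\cdot)-\ms p_t(y-\cdot)\|_1\le C|x-y|t^{-1/2}\quad(x,y\text{ sites}).
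\]
The quantity to be estimated is
\[
U=1+\sup_{0<t\le1}t^{4/5}\|J(\ms p_t)\|_{(p)},\qquad p=\tfrac72.
\]
It is finite at fixed cutoffs.

Consider the stationary finite-dimensional Langevin diffusion $\mathrm{d}\phi=(\Delta_a\phi-J)\Id t+\sqrt2\Id W$ for $t\in\RR$. Realize $X$ as the stationary solution of $\mathrm{d}X=(\Delta_a-1)X\Id t+\sqrt2\Id W$ with the same noise. At time zero,
\[
v:=\xi-X=-\int_0^\infty\eul^{-t}P_t(J-\xi)_{-t}\Id t.
\]
Writing $P_t=P_{t/2}^2$ and using translation invariance, we obtain for sites $x,y$
\begin{equation}\label{holder}
\|v(x)-v(y)\|_{(p)}\le CU\int_0^\infty\eul^{-t}\min\Big\{1,\frac{|x-y|}{\sqrt t}\Big\}(1+t^{-4/5})\Id t\le CU|x-y|^{2/5}.
\end{equation}
The field $v$ also obeys \eqref{apriori} and \eqref{size}, which do not involve $U$.

\begin{lem}\label{lem:scale}
For lattice functions $f$ and $rb_*\le1$,
\[
\|N_r(f)\|_{(p)}\le Cr^{-24/25}\big(b_*\|f\|_*+U\|f\|_1\big)+C\big(r^{-1/2}b^2+|b|^3\big)\|f\|_1 .
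\]
\end{lem}

\begin{proof}
If $r\le a^4$, then \eqref{size} is $O(r^{7/8})$ and $|\bar\epsilon_r|\le Cr^{3/4}$. The claim then follows directly from \eqref{Taylor} and \eqref{apriori}. So let $\ell=r^{1/4}>a$.

\emph{Step 1: Splitting the field.}
Partition the torus into boxes $\Box$ of cells, with side lengths between $\ell$ and $4\ell$. Let $v_\Box$ be the average of $v$ over $\Box$. When estimating at a point $x\in\Box$ we write
\[
\phi=X+w+\tilde v,\qquad w=b+v_\Box,\qquad\tilde v=v-v_\Box.
\]
By \eqref{apriori}, \eqref{size} and \eqref{holder},
\[
\|v_\Box\|_{(q)}\le C_q\ell^{-1/2},\qquad\|[\tilde v_{x,r}]\|_{(q)}\le C_qr^{1/2},\qquad\|\tilde v(y)\|_{(p)}\le CU\ell^{2/5}\quad(|y-x|\le4r).
\]
We claim that also $\|[\tilde v_{x,r}]\|_{(p)}\le CUr\ell^{2/5}$. For $r\le a$ this is clear. For $r>a$ we use $L^6\subset C^{-1/2}$. On a cube of side comparable to $r$ containing $x+B_{4r}$, expand $\tilde v$ into its average and the differences of successive dyadic averages. The difference at scale $s\ge a$ is constant on cubes of side $s$. Its normalized $L^6$-norm is therefore at most $C(r/s)^{3/p-1/2}$ times its normalized $L^p$-norm, which is of size $Us^{2/5}$ by \eqref{holder}. Since $\frac3p-\frac12=\frac5{14}<\frac25$, the sum over $s$ converges and the claim follows.

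Interpolating the two bounds on $[\tilde v_{x,r}]$ with weights $\frac9{10}$ and $\frac1{10}$, we find $p_1>p$ with
\begin{equation}\label{interp}
\|[\tilde v_{x,r}]\|_{(p_1)}\le CUr^{26/25}.
\end{equation}

\emph{Step 2: Terms bounded pointwise.}
All bounds in this step refer to $\|\cdot\|_{(p)}$ at the point $x$. By \eqref{Taylor}, replacing $\tilde j_r$ by $T_r$ in $N_r(x)$ costs
\[
Cr^{-3}(r|b|+r^{1/2})^5\le C(|b|^3+r^{-1/2}).
\]
Dropping $\tilde v$ from the cubic term costs $C(Ur^{-24/25}+r^{-1/2}b^2)$. Here we use \eqref{interp} and H\"older's inequality, except for the part proportional to $b^2$, where we use the bound $C_qr^{1/2}$. Dropping $\tilde v$ from the counterterm costs $CUr^{-9/10}$. The terms of second and third order in $w$ are at most
\[
C\big(r^{-1/2}(b^2+\ell^{-1})+|b|^3+\ell^{-3/2}\big).
\]

\emph{Step 3: The remaining terms.}
What is left is $Y_r+3r^{-1}w(Z_r+\epsilon_r-\bar\epsilon_r)$. Since $wf$ is constant on cells, $\epsilon_r-\bar\epsilon_r$ does not contribute. Lemma~\ref{lem:gauss} bounds $Y_r(f)$. It also bounds the term with $Z_r$ by
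\[
C(|b|+\ell^{-1/2})\,\ell^{1/2}\sum_\Box\|f\|_{L^2(\Box)}\le Cb_*\ell^{-3/2}\|f\|_*.\qedhere
\]
\end{proof}

\subsection{Summation over scales}

\begin{proof}[Proof of Proposition~\ref{prop:UV}]
\emph{Step 1: Closing the estimate.}
Let
\[
\mc B_n=1+|m_n^2|b_*+|h_n|+\sup_x\|I^1_{\rho\phi}(x)\|_{(p)},\qquad r_0=c_0b_*^{-6/5}.
\]
We choose $c_0\le1$ so small that the coefficient of $U\|f\|_1$ in Lemma~\ref{lem:scale}, integrated over $r\le c_0$, is at most $\frac14$. The other terms in that lemma integrate over $r\le r_0$ to at most $Cb_*^{9/5}\|f\|_*$.

For $r\ge r_0$ we apply Proposition~\ref{prop:kernel} with $\beta=rb$ and $l=1$. This gives
\[
\Big\|N_r(f)-r^{-3}\tilde j_r(rb)\int f\Big\|_{(p)}\le C\big(b_*^{1/80}r^{-5/2}+b_*r^{-1}\big)\|f\|_*,
\]
which integrates to at most $Cb_*^{19/10}\|f\|_*$. By \eqref{const},
\begin{align*}
\int_0^1\tilde j_r(rb)\frac{\mathrm{d}r}{r^3}&=4g^2b\int\Big(\frac1{k^2+M^2}-\frac1{k^2+g^2b^2+M^2}\Big)\frac{\mathrm{d}k}{(2\pi)^3}+O(|b|)\\
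&=\frac{|g|^3}\pi\,b|b|+O(|b|).
\end{align*}
The part $r\le r_0$ of this integral is $O(b_*^{9/5})$. We estimate $\Sigma\phi$ by Lemma~\ref{lem:lin}(ii) and \eqref{apriori}. Altogether,
\begin{equation}\label{master}
\Big\|J(f)-m_n^2\xi(f)-\frac{|g|^3}\pi b|b|\int f\Big\|_{(p)}\le Cb_*^{19/10}\tn f+\Big(C\mc B_n+\frac U4\Big)\|f\|_1 .
\end{equation}

Integration by parts gives $\EE J=0$. So \eqref{master} with $f=\ms p_1$ shows that
\[
\pi^{-1}|g|^3b^2\le C(b_*^{19/10}+\mc B_n)+U/4.
\]
With $f=\ms p_t$ we then get $U\le C(b_*^{19/10}+\mc B_n)+U/2$. Hence $U+b^2\le C\mc B_n$.

By \eqref{G1}, the last term in $\mc B_n$ is at most $CM^{-1}b_*^{1/40}$. Therefore $b$, $\mc B_n$ and $U$ stay bounded as $n\to\infty$.

\emph{Step 2: The limit.}
Tightness and the moment bounds now follow from \eqref{size}. Along a convergent subsequence, $\mc B_n\to\mc B$ by Section~\ref{ssec:prop}. This proves \eqref{UV1}.

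On the lattice, integration by parts gives $\EE[\partial_fA]=\EE[A\,(\phi(-\Delta_af)+J(f))]$. We take for $f$ the cell averages of a test function and insert \eqref{J}. By Lemma~\ref{lem:scale}, the scales $r<\ve$ contribute at most $C_f\mc B_n^2\ve^{1/25}\|A\|_{(2)}$.

All other terms converge. For $\Sigma\phi$ this follows from Lemma~\ref{lem:lin}(ii) and \eqref{apriori}. For the nonlinear terms it follows from continuity and the moment bounds. For fixed $r$, the constant $\bar\epsilon_r$ converges to its analogue $\epsilon_r^\infty$ for the free field on $\RR^3$. Put
\[
c_\ve=\dot I^\ve(0)+3\int_\ve^1\epsilon_r^\infty\frac{\mathrm{d}r}r .
\]
By \eqref{Ieps} and Lemma~\ref{lem:lin}(iii), equation \eqref{SD} then holds with $I^\ve_\phi(f)-c_\ve\phi(f)$ in place of $I_\ren(f)$, up to an error $C_f\mc B^2\ve^{1/25}\|A\|_{(2)}$.

The functions $A$ are dense in $L^2(\nu)$. So the limit $\ve\downarrow0$ exists in $L^2(\nu)$ at the rate stated in \eqref{UV2}, and \eqref{SD} holds. The first bound in \eqref{UV2} follows from \eqref{master} by the same duality, since $\tn{\ms Qf_\ell}\le C_f\ell^{-8/5}$.
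\end{proof}

\section{Reflection positivity in diagonal planes}\label{sec:diag}

In this section $a$ is fixed, and constants may depend on all parameters except $L$. For a finite family of weak gases let $\ms J$ denote the collection of their matrices. Let $\mathfrak p_\TT(h,\ms J_1,\ms J_2,\ms J_3)$ be the logarithm of the partition function per site, when the bonds in direction $e_j$ carry $\ms J_j$. This is a convex function. We consider it near a point with $\ms J_1=\ms J_2=\ms J_3$, on a neighborhood where the gases remain weak.

\begin{lem}\label{lem:pressure}
The limit $\mathfrak p=\lim_L\mathfrak p_{\TT_L}$ exists, and it equals $\lim_L\mathfrak p_{\TT_L'}$ if $\ms J_1=\ms J_2$. Moreover,
\begin{equation}\label{chess}
\mathfrak p(h,\ms J_1,\ms J_2,\ms J_3)\le\tfrac12\mathfrak p(h,\ms J_1,\ms J_1,\ms J_3)+\tfrac12\mathfrak p(h,\ms J_2,\ms J_2,\ms J_3).
\end{equation}
\end{lem}

\begin{proof}
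Write $V(\eta)=\int_0^1\langle\eta,\nabla V(s\eta)\rangle\Id s$. Then the total energy of the field and the gases is a sum of translates of an energy per site. By Lemma~\ref{lem:lin}(i) and the truncation after \eqref{G1}, this energy is approximated by a polynomially bounded function of range $R$ that does not depend on the torus. The error is $O(\eul^{-cR})$ in $L^1$, for every law whose one-site moments obey fixed bounds.

Take a Gibbs measure covered by Proposition~\ref{prop:cutoff}(iii), and its marginal on a cube of side $R'$. By Shearer's inequality, the entropy per site of this marginal is at least that of the whole measure. On any other large torus, place independent copies of the marginal on disjoint cubes that cover all but a vanishing fraction of the sites. On the remaining sites put independent standard Gaussians and empty gases. The energy per site changes by $O(\eul^{-cR})+O_R(1/R')+o(1)$.

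By the Gibbs variational principle, the upper limit of $\mathfrak p_\TT$ along the first family of tori is thus at most its lower limit along the second. This proves the first two statements. It also shows that $\mathfrak p\le\liminf_L\mathfrak p_{\TT_L'}$ in all cases.

The diagonal planes cut $\TT_L'$ into vertical columns. Each horizontal bond lies in exactly one column. The horizontal bonds of a column all have the same direction, which is $e_1$ for half of the columns. Apply the chessboard estimate to the horizontal gas interactions, with the measure that omits them as reference measure. This gives \eqref{chess} for $\mathfrak p_{\TT_L'}$, and hence for $\mathfrak p$.
\end{proof}

\begin{lem}\label{lem:generic}
Suppose that $\mathfrak p(h,\ms J,\ms J,\ms J)$ is differentiable at $(h,\ms J)$. Then $\bar\phi$ converges on $\TT_L$ to a constant in every $L^q$. Moreover, for each gas and any two species $v,w$, the probability of $\{\omega_0,\omega_{ae_3}\}=\{v,w\}$ has the same limit on $\TT_L$ and $\TT_L'$.
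\end{lem}

\begin{proof}
Differentiability in $h$ gives exponential concentration of $\bar\phi$, by Chebyshev's inequality.

Let $\ms Y$ be the symmetric matrix indicating the event in question. Let $\mc E\subset\RR^3$ be the subdifferential at $0$ of
\[
(t_1,t_2,t_3)\mapsto\mathfrak p(h,\ms J+t_1\ms Y,\ms J+t_2\ms Y,\ms J+t_3\ms Y).
\]
It is compact and invariant under permutations. By hypothesis $y_1+y_2+y_3$ is constant on $\mc E$. After subtracting a symmetric linear function, which preserves \eqref{chess}, we may assume that this constant is $0$.

Put $s=\max_{\mc E}|y_3|$. The derivative of \eqref{chess} in direction $(1,-1,0)$ gives
\[
\max_{\mc E}(y_1-y_2)\le\tfrac12\max_{\mc E}(-y_3)+\tfrac12\max_{\mc E}y_3\le s.
\]
On the other hand $(y_3-y_1)+(y_3-y_2)=3y_3$, so by symmetry the left side is at least $\frac32s$. Thus $s=0$.

Consequently $t\mapsto\mathfrak p(h,\ms J,\ms J,\ms J+t\ms Y)$ is differentiable at $0$. It is the limit of the corresponding convex functions on both families of tori. Their derivatives at $0$ therefore have the same limit, and these derivatives are the probabilities in question.
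\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:adm}]
Let $\ms V\subset a\ZZ^3$ be a cube of sites containing $0$ and $ae_3$. Consider the observable $O=\prod_{v\in\ms V}f_v(\phi(v))$, and a gas with species $\ms V$ and functions $f_v$. Let $\ms P(z,\ms J;\phi)$ be the probability, given $\phi$, that the sites $0$ and $ae_3$ carry the species $0$ and $ae_3$ in some order. By convergence of the Mayer expansion \cite[Chapter~4]{Ru}, $\ms P$ is analytic and bounded on a polydisc around $(z,\ms J)=0$, uniformly in $\phi$ and the torus.

We compute its Taylor coefficient of $\prod_{v\in\ms V}z_v\prod\ms J_{vw}$, where the second product runs over the bonds of $\ms V$. In the numerator and the denominator of $\ms P$, any monomial that contains $\ms J_{vw}$ also contains $z_vz_w$. Since $\ms V$ is connected, the denominator does not contribute. The coefficient is therefore
\[
\sum_\iota\prod_{v\in\ms V}f_v(\phi(\iota v)),
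\]
where $\iota$ runs over the injective maps from $\ms V$ to the lattice that send bonds to bonds and preserve the set $\{0,ae_3\}$. Such maps send plaquettes to plaquettes and elementary cubes to elementary cubes. So they are the restrictions of the $16$ lattice isometries that preserve this bond. The measures on both tori are invariant under these isometries. Hence the expectation of the coefficient is $16\,\EE O$ on both tori.

Let $l$ be the degree of our monomial. The positive $z$ and the positive definite $\ms J$ form an open cone. Evaluations at points of this cone span the dual of the space of polynomials of degree at most $l$. So there are finitely many points $y_i$ in the cone and numbers $\alpha_i$ such that the coefficient equals
\[
t^{-l}\sum_i\alpha_i\,\ms P(ty_i;\phi)+O(t),\qquad t\downarrow0,
\]
uniformly in $\phi$ and the torus.

Now let finitely many observables $O$ and $\ve>0$ be given. For each $O$ and each $i$ introduce one gas with parameters $ty_i$. Choose $t$ so small that the whole family is weak, also for nearby parameters, and the errors $O(t)$ are below $\ve$. A convex function is differentiable on a dense set. So after an arbitrarily small change of $(h,\ms J)$, Lemma~\ref{lem:generic} applies. The gases are independent given $\phi$, so the probabilities in that lemma are the expectations of the functions $\ms P$. For large $L$, the expectations of each $O$ on the two tori then differ by at most $\ve$.

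By Proposition~\ref{prop:cutoff}(iii), the laws of $\phi|_{B_n}$ lie in a weakly compact set that does not depend on the gases. The observables $O$ separate its points. Hence finitely many of them and a small $\ve$ ensure condition (b) of Definition~\ref{def:adm}. We do this for each member of a sequence $a_n\to0$. Taking $L_n$ large enough gives the remaining conditions.
\end{proof}

\section{Rotation invariance}\label{sec:rot}

Assume the hypotheses of Proposition~\ref{prop:rot}. Each unit normal $e$ of one of the nine planes gives an Osterwalder--Schrader Hilbert space. It is spanned by vectors $[A]$, where $A$ is a function of the field in $\{e\cdot x>0\}$. It carries a vacuum $\Omega$, a Hamiltonian $H\ge0$ and commuting momentum operators. Translation by $x$ is denoted by $\tau_x$.

\subsection{Two operator bounds}

\begin{lem}\label{lem:cone}
Let $e'\perp e$ be a unit vector such that $(e\pm e')/\sqrt2$ are also among the normals. Then the momentum $P$ in direction $e'$ satisfies $|P|\le H$.
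\end{lem}

\begin{proof}
Let $A$ be localized in a bounded region, with $|A|\le1$. Put
\[
\Upsilon(t,y)=\langle[A],\eul^{-tH+\ii yP}[A]\rangle.
\]
This is the correlation of two bounded local functions displaced by $te+ye'$. Let $t_0$ be large compared with their supports, and put $u_\pm=t-t_0\pm y$. Represent $\Upsilon$ in the Hilbert spaces of the normals $(e\pm e')/\sqrt2$. This shows that, for real $u_\mp$, it extends holomorphically to $\operatorname{Re}u_\pm>0$ and is bounded by $1$.

The Malgrange--Zerner theorem \cite{Ep} states that a continuous function with bounded separate extensions to two strips extends, with the same bound, to their convex hull. We apply it in the variables $\ln u_\pm$. It extends $\Upsilon$ to $|\arg u_+|+|\arg u_-|<\pi/2$. For real $t$ this region contains the disc $|y|<t-t_0$.

Since $\Upsilon(t,\cdot)$ is the Fourier transform of a positive measure, it follows that $\langle[A],\eul^{-tH+sP}[A]\rangle\le1$ for real $|s|<t-t_0$. Letting $t\to\infty$ with $s/t$ fixed proves the claim.
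\end{proof}

If $A$ depends on the field in the slab $|e\cdot x|\le\ve$, define $\hat A[B]=[\tau_{\ve e}A\cdot\tau_{2\ve e}B]$.

\begin{lem}\label{lem:phibound}
If the real vector field $Y$ is supported in this slab, then the operator $\hat\xi(\operatorname{div}Y)$ has norm at most $3\|Y\|_2$.
\end{lem}

\begin{proof}
Iterating the Schwarz inequality gives the multiple reflection bound \cite[Section~10.5]{GJ},
\[
\|\hat A\|\le\limsup_{N\to\infty}\|A_1\cdots A_{2N}\|_{(2)}^{1/(2N)},
\]
where the $A_i$ are the successive reflections of $A$ into adjacent slabs. Take $A=\exp(z\xi(\operatorname{div}Y))$ with $z\in\CC$. The reflected vector fields have disjoint supports, and $\|\operatorname{div}Y\|_{-1}\le\|Y\|_2$. So $\|\hat A\|\le\exp(|z|^2\|Y\|_2^2)$. Now use Cauchy's estimate on the circle $|z|=1/\|Y\|_2$.
\end{proof}

\subsection{Continuation in the angle}

\begin{proof}[Proof of Proposition~\ref{prop:rot}]
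It suffices to treat the rotations $R_\theta$ of the plane spanned by $e_1,e_2$. Fix real Schwartz functions $\zeta_1,\dots,\zeta_k$ of the third coordinate whose Fourier transforms vanish on $(-\mu,\mu)$ for some $\mu>0$. Define a real distribution $S$ on $(\RR^2)^k$ by
\[
S(\vp_1\otimes\dots\otimes\vp_k)=\EE\prod_i\xi(\vp_i\otimes\zeta_i).
\]
Such test functions are total for $\|\cdot\|_{-1}$, and the law of $\xi$ is determined by its moments. So we only have to show that $S$ is rotation invariant. In this proof $x_1,\dots,x_k$ denote points of $\RR^2$. We use the four reflection normals $e$ in this plane, which are spaced by $\pi/4$, and write $e'$ for $e$ turned by $\pi/2$.

\emph{Step 1: Analyticity.}
Let the $\vp_i$ be supported in the disc of radius $\ve$. Suppose that, after relabeling, $e\cdot(x_{i+1}-x_i)>2\ve$ for all $i$. Then
\begin{equation}\label{chain}
S\Big(\bigotimes_i\tau_{x_i}\vp_i\Big)=\big\langle\Omega,\hat\xi(\vp_1\otimes\zeta_1)\,\ms T(x_2-x_1)\cdots\ms T(x_k-x_{k-1})\,\hat\xi(\vp_k\otimes\zeta_k)\Omega\big\rangle,
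\end{equation}
where $\ms T(y)=\exp(-(e\cdot y-2\ve)H+\ii(e'\cdot y)P)$. By Lemma~\ref{lem:cone}, $\ms T(y)$ is a holomorphic family of contractions on
\[
\operatorname{Re}(e\cdot y)-2\ve>|\operatorname{Im}(e'\cdot y)|.
\]
Each $\zeta_i$ is the derivative of a Schwartz function. So Lemma~\ref{lem:phibound} gives
\begin{equation}\label{opb}
\|\hat\xi(\vp\otimes\zeta_i)\|+\|\hat\xi(\nabla\vp\otimes\zeta_i)\|\le C\|\vp\|_2 .
\end{equation}
The Dirac measure is a finite sum of derivatives of $L^2$-functions with arbitrarily small support. Hence $S$ is real analytic near every configuration for which one of the four normals makes the numbers $e\cdot x_i$ distinct.

Let $\mc U$ be the set of configurations $x$ such that every $R_\theta x$ has this property. It is open and rotation invariant, and its complement is semialgebraic. Suppose that $x\notin\mc U$ has distinct points. Then, for some $\theta$, four equations $e\cdot R_\theta(x_i-x_j)=0$ hold, with four different normals and four different pairs $\{i,j\}$. Any three of these equations are linearly independent. Since $\theta$ is a single parameter, the complement of $\mc U$ has codimension at least two. So $\mc U$ is connected.

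\emph{Step 2: Angular Fourier modes.}
Identify $\RR^2$ with $\CC$, let $\bar\partial_i$ be the Cauchy--Riemann operator in $x_i$, and put $S'=\bar\partial_1\cdots\bar\partial_kS$. Let $S'_\ve$ be its mollification on scale $\ve$ in each variable.

Fix $x\in\mc U$. By compactness there is $t_0>0$ such that, for every real $\theta$, some normal $e$ separates the numbers $e\cdot R_\theta x_i$ by more than $t_0$. For real $y$ with $e\cdot y>0$ we have
\[
\operatorname{Re}(e\cdot R_{\ii s}y)-|\operatorname{Im}(e'\cdot R_{\ii s}y)|=\eul^{-|s|}\,e\cdot y.
\]
Thus \eqref{chain} continues $\theta\mapsto S'_\ve(R_\theta x)$ to $|\operatorname{Im}\theta|<\ln(t_0/2\ve)$, locally in $\operatorname{Re}\theta$. The local continuations agree on the real axis, so they fit together. By \eqref{opb} the continuation is bounded by $C\ve^{-k}$.

Its $j$-th Fourier coefficient is therefore $O(\ve^{|j|-k})$. Letting $\ve\downarrow0$, we see that $S'(R_\theta x)$ has no modes with $|j|>k$. The functions
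\[
S_j(x)=\frac1{2\pi}\int_0^{2\pi}\eul^{-\ii j\theta}S(R_\theta x)\Id\theta
\]
are real analytic on $\mc U$. Each $\bar\partial_i$ produces a factor $\eul^{-\ii\theta}$ under the integral. Hence
\[
\bar\partial_1\cdots\bar\partial_kS_j=0\quad\text{on }\mc U,\qquad j\ge1.
\]

\emph{Step 3: Removing the derivatives.}
Let $\Upsilon$ be a derivative of $S_j$ in the variables $x_2,\dots,x_k$, and suppose that $\bar\partial_1\Upsilon=0$ on $\mc U$. We claim that $\Upsilon=0$.

Let $(x_2,\dots,x_k)$ vary in a small neighborhood of a configuration of distinct collinear points, and let $|x_1|$ be large. The directions of the differences $x_i-x_l$ then lie, modulo $\pi$, in two short arcs. So these configurations belong to $\mc U$.

Test $\Upsilon$ in $x_2,\dots,x_k$. The result is holomorphic in $x_1$ outside a disc, so it is unchanged by radial mollification in $x_1$. It also decays like $\eul^{-\mu|x_1|/2}$. Indeed, for each $\theta$, one of the normals $\pm e_1,\pm e_2$ separates $R_\theta x_1$ from the other points by at least $|x_1|/2$. In the corresponding Hilbert space, Lemma~\ref{lem:cone} with $e'=e_3$ shows that $H\ge\mu$ on the vectors $[\xi(\vp\otimes\zeta_1)]$.

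A holomorphic function outside a disc with this decay vanishes. So $\Upsilon=0$ on an open subset of $\mc U$, and hence on all of $\mc U$. Applying the claim to one variable after the other gives $S_j=0$ for $j\ge1$. Since $S$ is real, it is rotation invariant on $\mc U$.

\emph{Step 4: The exceptional set.}
The distribution $S-S\circ R_\theta$ is supported in the complement of $\mc U$. For $1<q\le2$ we have $\|\vp\otimes\zeta_i\|_{-1}\le C\|\vp\|_{H^{-1}(\RR^2)}\le C_q\|\vp\|_q$. So on product test functions this distribution is bounded by $C_q\prod_i\|\vp_i\|_q$.

Insert a partition of unity of mesh $\ve$ in each variable. Only $O(\ve^{2-2k})$ of the resulting terms meet the complement of $\mc U$, and each is $O(\ve^{2k/q})$. For $q$ close to $1$ their sum tends to $0$. Hence $S=S\circ R_\theta$.
\end{proof}

\end{document}
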